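\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\paragraph}[1]{\vspace{.2cm}\noindent\textbf{#1}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Tight Worst-Case Open Addressing: Tower Cuckoo Hashing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present tower cuckoo hashing, an open-addressed hash table that stores $n$ keys in $(1+\epsilon)n$ slots and $O(\log n)$ words of metadata. A query makes $(1+o(1))\ln\epsilon^{-1}$ probes and, with high probability, every insertion and deletion takes worst-case time $O(\log\epsilon^{-1}/\log\log\epsilon^{-1})$. Both bounds are optimal, and both extend to $\epsilon=0$ with $n$ in place of $\epsilon^{-1}$. This improves the query, update and load bounds of Krapivin and Kuszmaul's braided cuckoo hashing, and answers their questions about the leading constant of the query cost and the $\log\log\epsilon^{-1}$ gap in the update time.
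\end{abstract}

\section{Introduction}

\defn{Cuckoo hashing} \cite{PR} gives each key a short list of slots and always stores the key in one of them. A query reads the list, so its cost is bounded in the worst case. The difficulty lies in the updates, which must move keys around to make room.

In a table with $n$ keys and $(1+\epsilon)n$ slots, the lists must have length about $\ln\epsilon^{-1}$, since otherwise more than $\epsilon n$ slots are on no list. Early constructions with lists of length $O(\log\epsilon^{-1})$ had insertion bounds superpolynomial in $\epsilon^{-1}$ \cite{FPSS,DW}. Kuszmaul and Mitzenmacher \cite{KM} achieved lists of length $\ln\epsilon^{-1}+O(1)$ with expected insertion time $O(\epsilon^{-1})$.

Krapivin and Kuszmaul \cite{KK} recently showed that updates can be exponentially faster. For $\epsilon\ge n^{-1/4}$, their \emph{braided cuckoo hashing} supports all operations in worst-case time $O(\log\epsilon^{-1})$ with high probability. They also proved that updates must move $\Omega(\log\epsilon^{-1}/\log\log\epsilon^{-1})$ keys on average.

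Among the questions they leave open are the following. Are fast updates compatible with $(1+o(1))\ln\epsilon^{-1}$ probes per query? Which of their two update bounds is tight? Can the load factor be raised to $1$?

\paragraph{This paper: Optimal probes and optimal updates at every load.} One data structure answers all three questions.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $0\le\epsilon\le1/2$ and $L=\ln\min\{\epsilon^{-1},n\}$. There is an open-addressed hash table with at most $(1+\epsilon)n$ slots and $O(\log n)$ words of metadata such that, on any oblivious polynomial-length update sequence with at most $n$ live keys at a time:
\begin{enumerate}
\item every query probes at most $L+O(L^{1-\delta})$ slots, for a constant $\delta>0$, and takes time $O(L)$;
\item with high probability in $n$, every operation succeeds, and every insertion and deletion takes time $O(L/\log(2+L))$.
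\end{enumerate}
\end{theorem}

Theorem~\ref{thm:lower} shows that the leading term of the first bound and the order of the second are optimal. The constants, including $\delta$, depend on the exponents of the sequence length and of the failure probability, and are far from practical.

As in \cite{KK}, the metadata may hold $O(\log n)$ keys, and this includes the case $\epsilon=0$. In our table it also records pending deletions, so a deleted key may stay in the array, invisible to queries, for $O(\log n)$ further updates. This is what lets a deletion be faster than a query.

The construction hashes each key to a \emph{class}, and all keys of a class have the same list. Each slot is open to $k$ classes, for a large constant $k$, in a pattern given by an expander. A list of length $d$ is therefore shared by about $d/k$ keys. This has two consequences. A slot is on the lists of about $d$ keys, so it is unusable with probability about $e^{-d}$, just as with independent probes. And a key that can fill a given empty slot is found in $O(1)$ expected time, by sampling from the list of one of the slot's classes.

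We stack these structures in a \emph{tower} whose levels shrink by a factor $L^{\Omega(1)}$, so that there are only $O(L/\log L)$ levels. Our main technical result is that short random walks find chains of moves through the tower from \emph{every} legal placement of a typical key set. We never need to know how the placement is distributed.

\paragraph{Related work.} Several ideas come from \cite{KK}: keeping the free slots in a small layer, restricting the hash functions so that deletions can run pullback chains, and handling larger $\epsilon$ with many small tables, two alternating backyards and a workspace for rebuilds. Their analysis rests on history independence, which we replace by expansion. Finding a suitable key by sampling is used in rainbow hashing \cite{BKZ} and in \cite{KK}. Smoothing updates through a logarithmic buffer, and backyards, are due to Arbitman, Naor and Segev \cite{ANS09,ANS10}.

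Our layout resembles that of expander codes \cite{SS}. Overlapping lists were studied in \cite{LP,Wal}, and expansion was used to analyze random-walk insertion in \cite{FMM,FPS}. Smaller bounds are possible in other settings: with expected query time \cite{BKZ,FKK}, or with adaptive queries \cite{BKZ25}.

\section{Preliminaries}

Each slot is empty (a \defn{hole}) or holds one key. Each key has a fixed list of slots, determined by the key and the hash functions. A query consults the metadata in $O(1)$ time and probes the list. As in \cite{KK}, we work on the word RAM with fully random hash functions. Only absent keys are inserted and only present keys are deleted. ``With high probability'' means with probability $1-O(n^{-\gamma})$, for any constant $\gamma$ fixed in advance.

Decreasing $\epsilon$ if necessary, we assume that $L$ exceeds a large constant, and $o(1)$ refers to $L\to\infty$. We write
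\[
\ell=L/\log L,\qquad W=\lceil\log n\rceil .
\]
We fix a large constant $\Lambda\ge100$ in terms of $\gamma$ and the sequence length, and then a large constant $k$ in terms of $\Lambda$.

We use Chernoff bounds, and the fact that decreasing events about disjoint sets of bins in a balls-and-bins process are negatively correlated \cite{DR}. We also use the following.
\begin{itemize}
\item \emph{McDiarmid's inequality} \cite{McD}. If changing one of $m$ independent inputs changes a function by $O(1)$, then it deviates from its mean by $y\sqrt m$ with probability at most $2e^{-\Omega(y^2)}$.
\item \emph{The Paley--Zygmund inequality.} If $X\ge0$, then $\Pr[X\ge\mathbb EX/2]\ge(\mathbb EX)^2/(4\mathbb EX^2)$.
\item \emph{Small dictionaries} \cite{PT}. A set of $O(\log n)$ words can be kept in linear space with worst-case $O(1)$-time updates, lookups and predecessor searches.
\item \emph{The Margulis expander} \cite[Theorem 8.2]{HLW}. For each $z$, there are eight explicit affine bijections of $\mathbb Z_z^2$, closed under inversion, whose graph has all nontrivial eigenvalues at most $5\sqrt2$ in absolute value.
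\end{itemize}

\section{Paper Outline}

Section~\ref{sec:layout} describes a tower, and Section~\ref{sec:typical} proves the properties of random key sets that we need. Section~\ref{sec:walks} describes the random walks and states the Walk Theorem, whose proof is deferred to Section~\ref{sec:proof}. Section~\ref{sec:high} proves Theorem~\ref{thm:main} for $\epsilon\le n^{-1/100}$, using one tower. Section~\ref{sec:all} handles larger $\epsilon$, using many. Section~\ref{sec:lower} gives the matching lower bounds.

\section{The Tower Layout}\label{sec:layout}

Let $R=\lfloor L^{1/(1000k)}\rfloor$, and let $D$ be the largest power of $8$ with $D^k\le\sqrt L$. Set
\[
b=\lceil(L+2L/R^{1/3})/D^k\rceil=\Theta(\sqrt L),\qquad d=bD^k,\qquad r=\lceil5\log_RL\rceil=O(1).
\]
Composing $\log_8D$ Margulis maps in all possible ways gives permutations $\pi_1,\dots,\pi_D$ of the $M=z^2$ \defn{vertices} $\mathbb Z_z^2$. A table of $O(D)$ words lets us evaluate them and their inverses in $O(1)$ time. Let $\Gamma$ be the symmetric transition matrix that applies a random $\pi_g$. Its nontrivial eigenvalues are at most $\lambda=D^{-1/17}\le R^{-25}$ in absolute value. In particular, every entry of $\Gamma^y$ is at most $1/M+\lambda^y$.

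\paragraph{Rooms.} A \defn{room} on $M$ vertices has a \defn{class} $(\kappa,v)$ for each color $\kappa\in[k]$ and vertex $v$. It has a \defn{bin} of $b$ slots for each vertex $a$, the bin's \defn{center}, and each tuple $(g_1,\dots,g_k)\in[D]^k$. The \defn{home classes} of this bin and of its slots are $(\kappa,\pi_{g_\kappa}(a))$ for $\kappa\in[k]$. Thus each class has $d$ home slots.

For a uniformly random home bin of $(\kappa,v)$, the center has distribution $\Gamma(v,\cdot)$. The vertex of its home class of any other color has distribution $\Gamma^2(v,\cdot)$.

\paragraph{Levels.} Given a target size $N'\in[e^L,e^{101L}]$, let $z_1=\lfloor\sqrt{N'/(R^2d)}\rfloor$ and $z_{i+1}=\lceil z_i/R\rceil$. Let $h=O(\ell)$ be the first index with $z_h\le R^9$, so that $z_h>R^8$. For $1\le i\le h$, level $i$ is one room with $z_i^2$ vertices. Level $0$ consists of as many rooms with $R^{12}$ vertices as fit in the remaining space.

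Fewer than $R^{12}d$ slots are left over. We use them to enlarge the bins of level $h$ equally, by a factor $1+O(R^{-4})$. This leaves fewer than $R^{18}D^k<L$ slots unused, so the resulting \defn{tower} has $N\in[N'-L,N']$ slots. Let level $i$ have $M_i$ vertices and $s_i$ slots. Then $s_i/s_{i+1}=(1+o(1))R^2$.

\paragraph{Shared slots.} Number the vertices of each level. For $i<h$, a class of level $i$ at vertex $v$ is \defn{attached} to the center $v\bmod M_{i+1}$ of level $i+1$. It may use $\lfloor b/R^3\rfloor$ \defn{shared slots} in each bin with that center. Different classes get different shared slots, which is possible because a center has $O(R^2)$ attached classes. A key stored in a shared slot of its class is a \defn{tenant}. The classes of level $i$ have
\[
f_i=\Theta(s_i/R^3)=\Theta(s_{i+1}/R)
\]
shared slots in total. Put $f_{-1}=f_h=0$.

\paragraph{The hash function.} A key hashes to level $i$ with probability $(s_i+f_i/2-f_{i-1}/2)/N$, and then to a uniformly random class of that level. This takes $O(1)$ time by predecessor search. Each class has probability $(1\pm O(1/R))\,d/(kN)$. The list of a key consists of the home slots and shared slots of its class. Its length is at most $L+3L/R^{1/3}$.

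Each bin of level $0$ is kept sorted, with its holes last. This is legal because level $0$ has no shared slots. An update can therefore locate a key of level $0$ in time $O(\sqrt L\log L+d/R^3)=O(\ell)$. Any other key can be located in time $O(L)$.

\section{Typical Key Sets}\label{sec:typical}

Fix a set $S$ of at most $N$ keys. A class is \defn{poor} if it has fewer than $d/(2k)$ keys, and a vertex is poor if one of its classes is. A \defn{ball} is the set of vertices within $r$ steps of $\Gamma$ from a given vertex. We call $S$ \defn{typical} if:
\begin{enumerate}
\item[(T1)] In each room, with $s$ slots say, the number of keys in any set of classes is within $s/R^4$ of its expectation.
\item[(T2)] No class has more than $d/2$ keys.
\item[(T3)] If $|S|\ge0.7N$, then no ball contains more than $\sqrt R$ poor vertices.
\end{enumerate}
We call $S$ \defn{robustly typical} if it is typical after removing any set of at most $\sqrt L$ keys.

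Call a room \defn{large} if $M\ge L^4$. All but $O(1)$ levels are large rooms. Every room has $M\ge R^{12}$. So when (T3) applies, the set $\mathcal P$ of poor vertices satisfies, pointwise,
\begin{equation}\label{eq:poor}
\Gamma\one_{\mathcal P}\le R^{-11}\ \text{ in every room},\qquad \Gamma^r\one_{\mathcal P}\le L^{-3}\ \text{ in every large room}.
\end{equation}
By averaging, the same bounds hold for higher powers of $\Gamma$ and for the density of $\mathcal P$.

Let $\sigma=L/\sqrt R$ and $t_0=\max\{L,e^{-L}N/8\}$. A bin is \defn{stuck} if each of its home classes has fewer than $\sigma$ keys. It is \defn{weak} for a family of sets if some set in the family has fewer than $2\sigma$ keys in each of its home classes.

\begin{lemma}\label{lem:typical}
Each of the following holds with probability at least $1-e^{-\Lambda L}$.
\begin{enumerate}
\item[(a)] A fixed set of at most $N$ keys is robustly typical.
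\item[(b)] For a fixed family of at most $L^4$ sets, each of size at least $(1-2/R)N$, the weak bins contain at most $t_0/R$ slots.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A set of classes deviates by $s/(2R^4)$ with probability $e^{-\Omega(ML/R^8)}$. A union bound over the $2^{kM}$ sets and all rooms gives (T1), with half the tolerance, except with probability $e^{-\omega(L)}$. A class violates (T2) with probability at most $(6/k)^{L/2}$. There are at most $e^{101L}$ classes, so a large $k$ suffices.

For (T3), call a class \emph{thin} if it has fewer than $0.6d/k$ keys. When $|S|\ge0.7N$, this has probability $e^{-\Omega(L)}$. A ball has $L^{O(1)}$ classes. By negative correlation, some ball has more than $\sqrt R$ thin classes with probability at most $N(L^{O(1)}e^{-\Omega(L)})^{\sqrt R}=e^{-\omega(L)}$. All three properties leave enough slack to remove $\sqrt L$ keys.

(b) Now call a class thin if it is thin for some set in the family. The same calculation shows that, except with probability $e^{-\omega(L)}$, the vertices with a thin class satisfy \eqref{eq:poor}.

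In each set, the home classes of a bin together expect at least $\mu=(1-O(1/R))d$ keys. So the bin is weak with probability at most
\[
L^4e^{-\mu}\bigl(e\mu/(2k\sigma)\bigr)^{2k\sigma}\le p:=\exp(-L-L/R^{1/3}).
\]
Let $y=\lceil\sqrt R\,t_0/L\rceil\ge\sqrt R$. The probability that there are $y$ weak bins with pairwise disjoint sets of home classes is at most
\[
(eNp/y)^y\le\bigl(8eL\,e^{-L/R^{1/3}}\bigr)^{y}=e^{-\omega(L)}.
\]
Otherwise, some $ky$ classes include a home class of every weak bin. All home classes of a weak bin are thin, so by \eqref{eq:poor} at most an $R^{-11}$ fraction of the home bins of any class are weak. Hence there are $O(ydR^{-11})\le t_0/R$ slots in weak bins.
\end{proof}

\section{Finding Chains by Random Walks}\label{sec:walks}

Updates are guided by a \defn{working level} $j$, near which we keep the holes. We call $j$ \defn{admissible} for a tower with $t$ holes if
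\[
t\le f_{j-1}/5\quad(\text{unless }j=0)\qquad\text{and}\qquad t\ge f_j/80 .
\]
A \defn{push} finds an eviction chain from a new key to a hole. A \defn{pull} finds a pullback chain that moves a hole from a level below $j$ up to level $j$. Both are random walks on classes. A walk only reads the table, and records the slots it passes through.

\paragraph{Steps.} Let $c$ be the current class.
\begin{itemize}
\item In a push, a \defn{sideways step} samples home slots of $c$ until it finds a hole or a key of another home class of the slot. It moves to that key's class.
\item In a pull, a sideways step samples home slots of $c$ until it finds a key of $c$. It moves to a uniformly random other home class of that slot.
\item An \defn{upward trial} samples one shared slot of $c$. A push crosses if the slot holds a key that is not a tenant, and moves to that key's class. A pull crosses if the slot holds a tenant, and moves to a uniformly random home class of the slot.
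\item A \defn{downward trial}, used only by pushes, samples a home bin of $c$, a class attached to its center, and one of that class's shared slots in the bin. It crosses to that class if the slot holds a tenant.
\end{itemize}
A push succeeds as soon as it samples a hole. A pull succeeds as soon as it crosses into level $j$.

\paragraph{Attempts.} A push \defn{attempt} starts at the class of the new key, and picks a target $j^*$ uniformly from $\{j-1,j,j+1\}\cap[0,h]$. A pull attempt on a bin starts at a random home class of the bin, and has target $j^*=j$.

The attempt begins with an \defn{opening} of $\lceil\log_RM\rceil$ sideways steps, where $M$ is the number of vertices of the room. It then repeats the following \defn{phase}, in which $q$ is the constant from Lemma~\ref{lem:hit}.
\begin{enumerate}
\item[(a)] Take a uniformly random number of sideways steps, between $0$ and $q+2$.
\item[(b)] If the current level is not $\max\{j^*,1\}$, make one trial toward that level. If instead the level is $1$ and $j^*=0$, make an \defn{excursion}: a downward trial followed, if it crosses, by $r+q+2$ sideways steps. An excursion that finds no hole is discarded, and the walk resumes where the excursion began.
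\item[(c)] Take $r$ sideways steps. If (b) moved the walk from level $0$ to level $1$, perform a new opening instead.
\end{enumerate}
The attempt fails if it runs for time $C\ell$, where $C$ is a large constant, or if its record contains more than $L^{1/3}$ slots of level $0$.

In a successful push, the new key may enter the first recorded slot, and the key in each recorded slot may enter the next. In a successful pull, each recorded key may enter the previous slot, beginning with the hole. We erase loops using a small dictionary, shift the keys along the resulting path, and re-sort the affected bins of level $0$. This takes time $O(\ell+L^{1/3}b\log b)=O(\ell)$.

\begin{theorem}[Walk Theorem]\label{thm:walk}
Suppose a typical set is stored in a tower in any legal way, with $t\ge L$ holes, and that $j$ is admissible.
\begin{enumerate}
\item If a bin below level $j$ has a hole and is not stuck, then a pull attempt on it succeeds with probability at least $1/(2k)$.
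\item If at most $t/2$ holes lie below level $j-1$, then a push attempt for any new key succeeds with probability at least $1/(2k)$.
\end{enumerate}
\end{theorem}

\paragraph{Technical overview.} Counting keys shows that about half of the shared slots between two levels hold tenants, unless there are many holes nearby. So a constant fraction of the classes can cross, but the placement decides which ones. A sideways step is dominated by a constant times a step of the expander, so the opening spreads the walk over its room. Each class owns only about a $1/k$ share of its home slots, which prevents any large set of classes from trapping the walk. Hence each level is crossed in $O(1)$ expected steps.

\paragraph{Jobs.} A push or pull \defn{job} repeats attempts until one succeeds, and fails after $\lceil2k\Lambda L\rceil$ attempts. After $\lceil\log L\rceil$ failed attempts, a pull job checks in time $O(L)$ whether its bin is stuck, and fails at once if so. Every job thus takes time $O(L\ell)$, and a job on a stuck bin takes time $O(\ell\log L)$.

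A job is \defn{regular} if Theorem~\ref{thm:walk} applies to it. Conditioned on the past, a regular job fails with probability at most $e^{-\Lambda L}$. Our algorithms issue jobs in $O(h)$ separate streams. By a Chernoff bound and a union bound, with high probability,
\begin{equation}\label{eq:regular}
\text{any $y$ consecutive regular jobs of a stream take total time }O((y+\log n)\ell).
\end{equation}

\section{Dynamic Placement at High Load}\label{sec:high}

In this section $\epsilon\le n^{-1/100}$, so $L=\Theta(\log n)$. We use one tower with $N'=\lfloor(1+\epsilon)n\rfloor$.

\subsection{The Algorithm}

\paragraph{Batches.} Group the updates into \defn{batches} of $W$. An update merely records itself in a small dictionary, and then runs a background process for $O(\ell)$ steps. During each batch, the background process applies the net effect of the previous batch. It is suspended only between single moves or swaps of keys. Queries are therefore correct if they first consult the records of these two batches and any keys held in the metadata.

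It remains to show that each batch can be applied in time $O(W\ell)$. From now on, time refers to the background process.

At the start of a batch, let $\bar t$ be the number of holes, and set
\begin{equation}\label{eq:j}
j=|\{\,i\in[0,h):\bar t\le f_i/20\,\}|.
\end{equation}
We remove each deleted key, and run a pull job on its bin if that bin is below level $j$. We then push the new keys in order of arrival, as long as at least $t_0$ holes remain afterwards. At most $n-N+\lceil t_0\rceil=O(L)$ keys are left over, and these wait in the metadata.

A batch changes the number of holes by $O(W)=o(f_{h-1})$. So $j$ is admissible throughout the batch, and changes by at most one between batches.

\paragraph{Sweeping.} Holes are left behind when $j$ increases and when a pull fails. To collect them, each level $i$ has a pointer that cycles through its bins and \defn{visits} each in turn. A visit runs pull jobs on the bin for as long as $i<j$ and the bin has a hole. It stops early if a job fails or after $2b$ jobs.

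In each batch we give time $C'W\ell$, for a large constant $C'$, to pointer $j-1$ (if $j\ge1$) and to one more pointer chosen round-robin. A pointer pauses only between jobs, which adds $O(L\ell)=O(W\ell)$ time.

\subsection{Analysis}

As long as all pushes succeed, the successive stored sets are determined by the update sequence alone. By Lemma~\ref{lem:typical}, all of them are typical with high probability. We may also assume that all regular jobs succeed. In particular, a pull fails only on a stuck bin.

Let $P=\lceil nL^2\rceil$. Group the batches into \defn{blocks} of about $n/L$ updates. The \defn{core} of a block is the set of keys present throughout it. A block is \defn{heavy} if $j\ge1$ at some point in it. Since $f_0=O(N/R^3)$, a heavy core has at least $(1-2/R)N$ keys.

A window of $P$ updates meets fewer than $L^4$ blocks. So, with high probability, in every such window at most $t_0/R$ slots lie in bins that are weak for its heavy cores. A bin that is stuck while $j\ge1$ is weak for the current core.

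\begin{lemma}\label{lem:sweep}
With high probability, whenever $i\le j-2$, every bin of level $i$ has received a complete visit that began within the last $P$ updates and after the last time that $j\le i$.
\end{lemma}
\begin{proof}
A cycle of a pointer costs $O(nL\ell)$, and each pointer receives $\Omega(\ell/h)=\Omega(1)$ time per update on average. So it completes two cycles in any $P$ updates. It remains to find a visit after the last time that $j\le i$, since the latest complete visit then meets both requirements.

After that time, $j$ equals $i+1$ while $\bar t$ falls from about $f_i/20$ to $f_{i+1}/20$. This takes $\Omega(f_i)$ updates, during which pointer $i$ receives time $\Omega(C'f_i\ell)$. We show that two cycles cost only $O(f_i\ell)$.

Scanning the bins costs $O(s_i)=O(f_i\ell)$, plus $O(b)=O(\ell)$ per job. Bins that are not weak gain no holes in this period, and every job on them removes a hole. So they account for at most $f_i/5$ jobs, all regular. Weak bins account for $O(t_0/R)=O(f_i/R)$ jobs, each of which is regular or takes time $O(\ell\log L)$. The bound follows from \eqref{eq:regular}.
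\end{proof}

\begin{lemma}\label{lem:holes}
Suppose the conclusion of Lemma~\ref{lem:sweep} holds. If a bin of level $i\le j-2$ has a hole when a push job begins, then a pull job on that bin has failed since the start of the visit given by that lemma.
\end{lemma}
\begin{proof}
Suppose not. Since the visit began, we have had $j>i$. So every deletion from the bin was followed by a successful pull, and no pull ended in the bin. Its number of holes therefore never increased, and each job of the visit decreased that number. The bin was full when the visit ended, and is still full.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\epsilon\le n^{-1/100}$]
By the two lemmas, all holes below level $j-1$ lie in weak bins, so there are at most $t_0/R\le t/2$ of them. Thus, by induction, every push is regular and succeeds.

Consider the time for one batch. Sweeping and regular jobs take time $O(W\ell)$. For the rest, we use the fact that $W$ independent events of probability $p$ include $y$ successes with probability at most $2^Wp^y$.

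A deleted key lies above level $0$ with probability $O(R^{-2})$. So with high probability there are $O(W/\log L)$ such keys, and locating all deleted keys takes time $O(W\ell)$.

The deleted keys are not in the current core, so their classes are independent of the bins that are weak for that core. If the block is heavy, each of these keys has such a bin on its list with probability $O(t_0L/N)\le e^{-L/2}$. With high probability, then, only $O(W/L)$ deletions cause an irregular job, and these take time $O(W\ell)$ in total.

The metadata consists of the batch records, the waiting keys, one walk, the pointers and the parameter tables. This is $O(\log n)$ words.
\end{proof}

\section{Supporting All Load Factors}\label{sec:all}

Now let $\epsilon>n^{-1/100}$. A single tower would be too tall, so we use many small ones. Each of them will occasionally receive an atypical set and stop working, so we also need a way to repair it.

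\subsection{Data Structure Description}

We use $Q=\lfloor(1+\epsilon/2)n/N\rfloor$ towers with $N'=\lceil\epsilon^{-3}\rceil$. Each key hashes to a uniformly random tower. Time is divided into \defn{rounds} of $\Delta$ updates, where $\Delta$ is the multiple of $W$ closest to $n/N^2$. There are two further components.
\begin{itemize}
\item Two \defn{backyards}. Each is an ordinary cuckoo hash table with two arrays of $10\Delta$ slots and a stash in the metadata. In each round one is \emph{old} and the other is \emph{new}, and they then swap roles.
\item A \defn{workspace}. Split the towers evenly into $K=N^8$ groups. In round $e$, the towers of group $e\bmod K$ are \defn{designated}. The workspace has $\lceil Q/K\rceil$ \defn{pages} of $N^6$ slots, one page for each tower of a group. Each key hashes to one slot in the page of its tower.
\end{itemize}
This uses at most $(1+\epsilon)n$ slots in all, and adds five slots to each list.

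Batches, deletions and sweeps work as in Section~\ref{sec:high}, with three changes. Inserted keys go to the new backyard. All towers use the working level \eqref{eq:j} with $\bar t=N-|S|/Q\ge\epsilon N/3$, where $S$ is the live set. Pointer $i$ cycles through level $i$ of all the towers, one tower after another.

Each batch also spends time $O(W\ell)$ on the following three stages, which must be completed within the round.
\begin{enumerate}
\item \textbf{Drain.} Empty the old backyard. A key goes to its workspace slot if its tower is designated and the slot is free. Otherwise we run a push job for it, and move it to the new backyard if the job fails.
\item \textbf{Rebuild.} Take the designated towers one at a time. Move the tower's keys to their workspace slots, where these are free. Then \defn{refill} the tower from the first $N$ keys of its page, in page order. For each key, compute $j'$ by \eqref{eq:j} from the tower's own number of holes, visit all its bins below level $j'-1$, and push the key, using $j'$ as the working level. No other jobs run in the tower until the refill ends. Finally, visit all its bins using the global $j$.
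\item \textbf{Clear.} Move any keys left in the workspace to the new backyard.
\end{enumerate}
Rebuilds take deterministic time $O(N^6)$ per tower, and so $O(n/N^3)$ per round.

\subsection{Bounding the Number of Bad Towers}

Let $S_e$ be the live set at the start of round $e$. Blocks are now unions of rounds, again with about $n/L$ updates. The \emph{recent cores} of round $e$ are those of the heavy blocks that meet round $e$ or the $P$ updates before it.

Give each triple (tower, round, $y\le N^3$) an independent coin that is \emph{unlucky} with probability $e^{-\Lambda L}\le N^{-30}$. We couple the execution with these coins so that the $y$-th job of the tower in that round, if regular, fails only when its coin is unlucky.

A tower \emph{behaves} in round $e$ if the following hold, with all sets restricted to the keys that hash to it.
\begin{enumerate}
\item[(G1)] It has $|S_e|/Q\pm\epsilon N/20$ keys of $S_e$, and at least $(1-2/R)N$ keys of each recent core. At most $\sqrt L/2$ of its keys are updated in the round.
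\item[(G2)] $S_e$ is robustly typical, and at most $t_0/R$ slots lie in bins weak for the recent cores.
\item[(G3)] None of its coins for the round is unlucky.
\item[(G4)] If it is designated, then the keys of $S_e$ have distinct workspace slots. Every prefix of them in page order is robustly typical. For each prefix of size at least $(1-2/R)N$, at most $t_0/R$ slots lie in bins weak for that prefix.
\end{enumerate}
A tower is \defn{good} in round $e$ if it behaves in rounds $e-K,\dots,e$, and \defn{bad} otherwise. It is \defn{sound} if it is good and not designated. These notions depend only on the update sequence, the coins, and the hash functions other than those of the backyards.

\begin{lemma}\label{lem:bad}
In any round, a given tower is bad with probability at most $2N^{-4}$. With high probability, $O(Q/N^4)$ towers are unsound, and the bad ones receive $O(n/N^4)$ keys of $S_e$.
\end{lemma}
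\begin{proof}
The size bounds in (G1) fail with probability $e^{-\Omega(\epsilon^2N)}+e^{-\Omega(N/R^2)}=e^{-\omega(L)}$. The expected number of updated keys is $O(1/N)$, so the last part of (G1) also fails with probability $e^{-\omega(L)}$.

Condition (G4) applies in at most two of the rounds, and a collision in one of them has probability at most $N^{-4}$. The page order is independent of the classes. By Lemma~\ref{lem:typical}, all remaining conditions therefore fail with probability $O(N^{-27})$ per round. This proves the first claim.

The number of bad towers depends on the hashes of $O(nN^6)$ keys and on the coins of the $Q$ towers. Changing one of these changes it by at most $2$. Since $N\le n^{0.031}$, McDiarmid's inequality bounds it by $3Q/N^4$ with high probability. There are only $O(Q/N^8)$ designated towers.

The bad towers receive at most $2N$ keys each, plus the total excess of all towers over $2N$. This excess has mean $ne^{-\Omega(N)}$, and changing one key's hash changes it by at most $1$. A second use of McDiarmid's inequality finishes the proof.
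\end{proof}

\begin{lemma}\label{lem:sound}
Suppose that so far all batches and rounds have finished on time, and the conclusion of Lemma~\ref{lem:sweep} has held, counting visits skipped during a refill. Let a tower be good in round $e$. Then no key of it that is in $S_e$ is moved to the new backyard by the three stages. If the tower is sound, then in round $e$ its jobs are regular and succeed, except for pulls on stuck bins.
\end{lemma}
\begin{proof}
The tower behaves in every round since its last rebuild, inclusive, or since the start if there has been none. We use induction over these rounds. In each of them the tower sees $O(N^2)$ jobs, because a pointer needs at least $Q\gg\Delta\ell$ steps for a cycle. So by (G3), its regular jobs succeed.

In the rebuild round, all of its old keys reach the page by (G4). During the refill, the stored set is always a prefix with at most $\sqrt L/2$ keys deleted. Hence it is typical, it leaves at least $t_0$ holes, and $j'$ is admissible. After the visits, the holes below level $j'-1$ lie in bins weak for the prefix or come from those deletions. There are at most $t_0/R+\sqrt L\le t/2$ of them. So every push of the refill is regular.

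After the refill, and in any later round $e'$, the tower stores all its keys of $S_{e'}$ except some that were updated in rounds $e'-1$ and $e'$. This set is typical. By (G1), the number $t$ of holes lies in $[\bar t/2,2\bar t]$ and is at least $t_0$, so $j$ is admissible. Thus pulls fail only on stuck bins. Since $\sqrt L\le\sigma$, such bins are weak for the current core.

Now apply Lemma~\ref{lem:holes}. If the visit from Lemma~\ref{lem:sweep} began before the refill ended, use instead the later visit that concludes the rebuild. By (G2), at most $t_0/R$ holes lie below level $j-1$. So every push is regular, and the drain places all of the tower's keys.
\end{proof}

\subsection{Completing the Proof}

We need a standard fact about cuckoo graphs, of the kind used in \cite{ANS09}.

\begin{lemma}\label{lem:cuckoo}
View a fixed set of at most $2\Delta$ keys as edges between the two arrays of a backyard. With high probability, the component sizes of any fixed $W$ of these keys sum to $O(\log n)$, and the components with more edges than vertices have $O(\log n)$ edges in total.
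\end{lemma}
\begin{proof}
Explore the graph from the endpoints of the $W$ keys. The number of new edges at each explored slot is dominated by a binomial with mean $2/9$. So by a Chernoff bound, the exploration stops after $O(\log n)$ edges. Each edge leads to a previously seen slot with probability $O(\log n/\Delta)$, so this happens $O(1)$ times. Hence each component contains $O(1)$ of the $W$ keys, which gives the first claim.

By the stash theorem of \cite{KMW}, for each constant $y$, removing $y$ edges leaves no component with more edges than vertices, except with probability $O(\Delta^{-y})$. So there are $O(1)$ such components, each of size $O(\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\epsilon>n^{-1/100}$]
We verify the hypotheses of Lemma~\ref{lem:sound} by induction on time.

\emph{Backyards.} In round $e$, the new backyard receives only keys updated in that round and keys of $S_e$ in bad towers. This is a set of at most $2\Delta$ keys, independent of the backyard's hash functions, so Lemma~\ref{lem:cuckoo} applies to it. A cuckoo insertion takes time linear in the size of the key's component. It stashes a key only if that component has more edges than vertices. So the stash has size $O(\log n)$, the insertions of a batch take time $O(\log n)$, and those of the three stages take time $O(\Delta)$.

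\emph{Rounds.} The drain runs $O(\Delta)$ regular jobs and $O(n/N^4)$ others. By \eqref{eq:regular}, the three stages take time $O(\Delta\ell)$.

\emph{Sweeps.} The bound of $P$ updates in Lemma~\ref{lem:sweep} is unchanged. The period with $j=i+1$ now lasts $\Omega(Qf_i)\gg\Delta$ updates. During it, pointer $i$ stays in each tower for at most two rounds. If the tower is sound in both, the proof of Lemma~\ref{lem:sweep} charges it $O(f_i)$ regular jobs and $O(f_i\ell)$ further time. All other towers together cost $O((Q/N^4)NL\ell)=o(\Delta\ell)$ per round. So two cycles again fit in the period.

\emph{Deletions.} Locating the deleted keys of a batch takes time $O(W\ell)$ as before. A deleted key causes an irregular job only if its tower is unsound, or if the block is heavy and the key's list meets a bin that is weak for the current core.

Reveal the towers of the deleted keys. With high probability, $O(W/L)$ of these keys are in designated towers, and $O(1)$ share a tower with another. Now reveal the contents of the remaining keys' towers one at a time. With high probability, these towers together contain at most $\sqrt n$ of the $O(nN^6)$ relevant keys. Conditioning on the earlier towers and on the one known key thus changes the means in (G1) by $O(1)$. The proof of Lemma~\ref{lem:bad} still shows that the next tower is bad with probability at most $2N^{-4}$.

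The deleted key is not in the core. So the probability that its tower is good and its list meets a weak bin is at most $e^{-L/2}$. Each of these keys therefore causes an irregular job with conditional probability at most $e^{-L/3}$. With high probability there are $O(W/L)$ irregular jobs, and they take time $O(W\ell)$.

Every batch thus takes time $O(W\ell)$, and the metadata is still $O(\log n)$ words.
\end{proof}

\section{Matching Lower Bounds}\label{sec:lower}

The first bound below is the standard counting argument. The second is due to Krapivin and Kuszmaul \cite{KK}. We give a short proof, using their displacement paths, that allows for keys held in the metadata.

\begin{theorem}\label{thm:lower}
Consider a table with $m\in[n,(1+\epsilon)n]$ slots, in which distinct keys have independent, identically distributed lists of length at most $d$. Suppose that, with high probability, the set of keys in the array always differs from the live set in $O(\log n)$ keys. Then $d\ge L-O(\log L)$, and some sequence of updates at full capacity forces $\Omega(L/\log d)$ expected moves per update.
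\end{theorem}
\begin{proof}
Insert $n$ keys. By convexity, the expected number of slots on no key's list is at least $m(1-d/m)^n$. If $d\le\ln n$, this is $\Omega(ne^{-d})$. It must be at most $\epsilon n+O(\log n)$, which gives the first bound.

Let $\bar\epsilon=\max\{\epsilon,n^{-1/2}\}$ and $y=\lceil4\bar\epsilon n\rceil$. Delete $y$ uniformly random keys, and insert $y$ fixed new keys. From each new key in the array, go to its final slot, then to the final slot of that slot's initial occupant, and so on. These paths are disjoint, and every key on them has been written to a new slot. At most $\epsilon n+O(\log n)$ of them end at a slot that did not initially hold a deleted key. So at least $y/2$ end at a slot that did.

Let $x$ be the largest integer with $d^x\le\bar\epsilon^{-1/2}$. At most $2yd^x$ slots can be the end of a path with at most $x$ keys, and this set is determined before the deletions are chosen. In expectation it contains $O(y^2d^x/n)=o(y)$ deleted keys. Hence $\Omega(y)$ paths have at least $x+1=\Omega(L/\log d)$ keys.
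\end{proof}

\section{Proof of the Walk Theorem}\label{sec:proof}

Fix the placement and let $\theta=t/N$. If $j\ge1$, which is always the case for a pull, then $\theta=O(R^{-3})$. Call a room \defn{rich} if at least an $R^{-21}$ fraction of its slots are holes.

\subsection{Counting Tenants}

Let $F_i$ be the number of keys of level $i$ that are tenants. Let $U_i=O(Rf_i)$ and $H_i$ be the numbers of slots and holes above level $i$. The expected number of keys that hash above level $i$ is $(1-\theta)(U_i-f_i/2)$. So (T1) gives
\begin{equation}\label{eq:flow}
F_i=f_i/2+\theta(U_i-f_i/2)-H_i\pm o(f_i).
\end{equation}
Similarly, consider a room $\rho$ of level $0$, with $H_\rho$ holes, whose classes have $f_\rho$ shared slots. The number of its keys that are tenants is
\begin{equation}\label{eq:room}
F_\rho=(1/2-\vartheta\pm o(1))f_\rho+H_\rho,\qquad\text{where }\vartheta=\theta(s_0+f_0/2)/f_0\le t/f_0 .
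\end{equation}

A direction out of a room is \defn{open} if at least a quarter of the shared slots in that direction let a trial cross or find a hole.

\begin{lemma}\label{lem:open}
For a pull, every room below level $j$ is open upward. For a push:
\begin{enumerate}
\item every room of level $0$ is rich or open upward;
\item if $j\ge1$, then every level $i$ with $1\le i<h$ is open upward;
\item if level $i+1$ is not rich, then $F_i\ge(1/2-o(1))f_i$, so that level is open downward.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i<j$ we have $H_i\le t\le f_i/5$ and $\vartheta\le1/5$, so \eqref{eq:flow} and \eqref{eq:room} give the claim for pulls. Item 1 holds because $H_\rho=o(f_\rho)$ in a room that is not rich. Item 2 holds because $\theta U_i=o(f_i)$. In item 3, we have $H_i\le R^{-21}s_{i+1}+U_{i+1}=o(f_i)$.
\end{proof}

A trial from a uniformly random class samples each relevant shared slot with at least half the uniform probability. So in an open direction, at least $1/16$ of the classes have a trial that crosses or finds a hole with probability at least $1/16$.

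\subsection{Walking Within a Room}

In this subsection the room has $M$ vertices and $s$ slots, and $d$ denotes its own number of home slots per class.

We analyze an \emph{idealized} walk that never stops. When a sideways step of a push meets a hole, the idealized walk continues to a random other home class of the slot. When a pull is at a poor class, the idealized step accepts the first home slot it samples. The very first step of a pull is not idealized, and we treat it separately. The real and idealized walks agree until a push succeeds or a pull arrives at a poor class.

By (T2), a push accepts at least a third of the home slots. A pull accepts at least a $1/(3k)$ fraction of them. So an idealized step takes $O(1)$ expected time, and moves from vertex $v$ to vertex $v'$ with probability at most $3k\,\Gamma^2(v,v')$.

For a measure $\nu$ on the classes, let $\nu(v)$ be the mass at vertex $v$, and put $\|\nu\|^2=M\sum_v\nu(v)^2$. A distribution is \defn{flat} if $\|\nu\|\le7k$. By Cauchy--Schwarz, a set of vertices of density $\beta$ has mass at most $\sqrt\beta\,\|\nu\|$.

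\begin{lemma}\label{lem:flat}
After $y$ sideways steps from a distribution $\nu$, the norm is at most $6k+R^{-y}\|\nu\|$. Sideways steps preserve flatness, and an opening always ends in a flat distribution. For a trial between two levels above level $0$, the measure of the walks that cross has norm $O(\|\nu\|)$.
\end{lemma}
\begin{proof}
One step gives norm at most $3k(1+\lambda\|\nu\|)\le3k+\|\nu\|/R$. Iterate, and note that $\|\nu\|\le\sqrt M$ always holds. An upward trial is dominated by $k$ times the map $v\mapsto v\bmod M_{i+1}$ followed by $\Gamma$. A downward trial is dominated by $\Gamma$ followed by a uniform choice of an attached vertex. The fibers of this map have sizes within a factor $2$ of each other, so both operators have norm $O(1)$.
\end{proof}

Let $\zeta=1/(256k^2)$.

\begin{lemma}\label{lem:hit}
There are constants $q$ and $\eta>0$ with the following property. Let $Z$ contain at least a $\zeta$ fraction of the classes of a room, and start from a flat distribution. Then for some $y\le q$, with probability at least $\eta$, the walk is in $Z$ after exactly $y$ sideways steps or, if it is a push, has met a hole by then.
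\end{lemma}
\begin{proof}
Let $A$ be a set of classes with density $\alpha$, and with density $\alpha_\kappa$ in color $\kappa$. Given the center $a$ of a random bin, its home classes are independent. The one of color $\kappa$ lies in $A$ with a probability whose average distance from $\alpha_\kappa$, over $a$, is at most $\lambda$. So the fraction of slots with all home classes in $A$ is at most
\[
\textstyle\prod_\kappa\alpha_\kappa+k\lambda\le\alpha^2+o(1).
\]
Likewise, the fraction with no home class in $A$ is at most $(1-\alpha)^2+o(1)$.

Say that a step from $A$ \emph{escapes} if it leaves $A$ or meets a hole. Consider a push. At least $(2\alpha-\alpha^2-o(1))s$ slots have a home class in $A$. By (T1), at most $(\alpha+o(1))s$ of them hold a key of $A$ or a tenant. Each of the others contributes at least $1/d$ to the escape probability of some class of $A$.

For a pull, (T1) and \eqref{eq:poor} show that at least $(\alpha-o(1))s$ home slots hold keys of classes of $A$ that are not poor. All but $(\alpha^2+o(1))s$ of them have a home class outside $A$, and each of these contributes at least $1/(kd)$.

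In both cases, the escape probabilities of the classes in $A$ sum to at least
\[
(\alpha(1-\alpha)-o(1))\,M/k.
\]
Let $\beta=1/(400k^3)$ and $\xi=\beta\zeta/(4k^2)$. If $\beta\le\alpha\le1-\zeta$, this sum is at least $2\xi kM$. Hence at least $\xi kM$ classes of $A$ escape with probability at least $\xi$.

Start with the complement of $Z$, and repeatedly remove all classes that escape with probability at least $\xi$. After $q=\lceil1/\xi\rceil$ iterations, the remaining set has density at most $\beta$. Its mass under a flat distribution is at most $7k\sqrt{k\beta}<1/2$. From any other class, the walk reaches $Z$ or meets a hole within $q$ steps with probability at least $\xi^q$. Take $\eta=\xi^q/(2q+2)$.
\end{proof}

\begin{lemma}\label{lem:rich}
In a rich room, from at least a $\zeta$ fraction of the classes, a push meets a hole within two sideways steps with probability $\Omega(R^{-21})$.
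\end{lemma}
\begin{proof}
If $|S|<0.7N$, then by (T1) at least a quarter of the slots are holes, and the claim is immediate. Otherwise \eqref{eq:poor} holds, so at most an $R^{-22}$ fraction of the slots have only poor home classes.

For a class $c$ that is not poor, let $g_0(c)$ be the fraction of its home slots that are holes. For a poor class, let $g_0(c)=0$. The mean $\bar g$ of $g_0$ is at least $R^{-21}/(2k)\ge\lambda$. Define
\[
g_1(c)=\frac1d\sum g_0(c'),
\]
where the sum is over the home slots of $c$ that hold a key of another home class $c'$. From $c$, a push meets a hole within two steps with probability at least $g_1(c)$.

A class that is not poor holds at least $d/(3k)$ of its home slots, and each is counted by $k-1$ other classes. So $g_1$ has mean at least $\bar g/4$.

On the other hand, $g_1(\kappa,v)\le(\Gamma^2G)(v)$, where $G(v)=\sum_{\kappa'}g_0(\kappa',v)\le k$. So the root mean square of $g_1$ is at most $k\bar g+k\lambda\le2k\bar g$. By the Paley--Zygmund inequality, $g_1\ge\bar g/8$ on at least a $\zeta$ fraction of the classes.
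\end{proof}

\begin{lemma}\label{lem:excursion}
Suppose that level $1$ is not rich, and that a fraction $\psi=\Omega(R^{-5})$ of the rooms of level $0$ are rich. Then from at least a $\zeta$ fraction of the classes of level $1$, an excursion meets a hole with probability $\Omega(R^{-26})$.
\end{lemma}
\begin{proof}
We first show that the rich rooms have at least $\psi f_0/5$ tenants. If $\vartheta\le1/4$, then by \eqref{eq:room} every room has at least $f_\rho/5$. If $\vartheta>1/4$, then the rooms that are not rich have at most $(1/4+o(1))f_0$ in total, whereas $F_0\ge(1/2-o(1))f_0$ by Lemma~\ref{lem:open}.

Let $g(c)$ be the probability that a downward trial from $c$ enters a rich room. Its mean is at least $\psi/10$. Also $g(\kappa,v)\le(\Gamma G)(v)$, where $G(a)$ is the fraction of the classes attached to $a$ that lie in rich rooms. The mean of $G$ is at most $2\psi$, so the root mean square of $g$ is at most $2\psi+\lambda\le3\psi$. By the Paley--Zygmund inequality, $g\ge\psi/20$ on at least a $1/3600\ge\zeta$ fraction of the classes.

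Inside a rich room of level $0$, the first $r$ steps produce a flat distribution. By Lemmas~\ref{lem:hit} and~\ref{lem:rich}, the next $q+2$ steps meet a hole with probability $\Omega(R^{-21})$.
\end{proof}

\subsection{Analyzing an Attempt}

\paragraph{The first random choice.} For a pull, with probability at least $1/k$ the starting class has at least $\sigma$ keys. At least $\sigma/2$ of them are in home slots. The first step then takes expected time $O(\sqrt R)$ and is dominated by $O(\sqrt R)\,\Gamma^2$.

For a push, the levels above $j+1$ have $O(f_j/R)=o(t)$ slots. So one of the levels $j-1,j,j+1$ has at least $t/8$ holes. If $j<h$, its density of holes is $\Omega(R^{-5})$. If $j=h$, the density is at least $R^{-21}$, because $t\ge L$ and $s_{h-1}=O(R^{20}L)$. Hence either one of these levels is a rich level above level $0$, or $j\le1$ and Lemma~\ref{lem:excursion} applies. With probability at least $1/3$, the target $j^*$ is that rich level in the first case and is $0$ in the second.

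Condition on these choices. It suffices to show that the attempt then succeeds with probability at least $0.8$.

\paragraph{The phases.} Give each phase of the idealized walk an \emph{outcome}, determined by parts (a) and (b) alone. The outcome is \emph{finished} if these parts meet a hole or, for a pull, reach level $j$. Otherwise it is \emph{crossed} or \emph{stayed}. Call an outcome \emph{rare} if its probability, given the earlier outcomes, is less than $L^{-2}$. Stop the walk at the first outcome that is finished or rare.

Given the earlier outcomes, every phase starts from a flat distribution. After an opening, this is Lemma~\ref{lem:flat}. Otherwise, the measure after parts (a) and (b) of the previous phase has norm $O(1)$. Conditioning on an outcome that is not rare raises the norm to $O(L^2)$. The $r$ steps of part (c) then restore flatness, since $R^{-r}\le L^{-5}$.

By Lemma~\ref{lem:open} and the choice of target, in every phase one of three things holds: the required direction is open, the room is rich, or the phase makes an excursion to which Lemma~\ref{lem:excursion} applies. (A push moves up from a level $i\ge1$ only if $j^*\ge2$, and then $j\ge1$.) Part (a) takes any given number of steps with probability $1/(q+3)$. So Lemmas~\ref{lem:hit}--\ref{lem:excursion} show that each phase is of one of two kinds:
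\begin{enumerate}
\item[(i)] it crosses or finishes with probability $\Omega(1)$; or
\item[(ii)] it finishes with probability $\Omega(R^{-26})$.
\end{enumerate}
Every phase of a pull is of kind (i).

The walk crosses at most $h$ times, so the expected number of phases is $O(h+R^{26})=O(\ell)$. A rare outcome therefore occurs with probability $O(\ell/L^2)=o(1)$. There are at most two openings, each of $O(\ell)$ steps, so the expected total time is $O(\ell)$. By Markov's inequality, it exceeds $C\ell$ with probability at most $0.1$.

The recorded slots of level $0$ come from the starting room and from the last excursion. Their expected number is $O(R^{26})$, so it exceeds $L^{1/3}$ with probability $o(1)$. This proves the theorem for pushes.

\paragraph{Avoiding poor classes.} For a pull, it remains to show that the walk arrives at a poor class with probability $o(1)$. By \eqref{eq:poor}, any single step or trial does so with probability $O(R^{-10})$. We apply this bound to the following, which comprise $O(1)$ steps in expectation:
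\begin{itemize}
\item the first $r+1$ steps of each opening;
\item the openings in rooms that are not large;
\item the phases in which the current room or the one above it is not large.
\end{itemize}
Any later step of an opening in a large room ends a run of $r$ idealized steps. By \eqref{eq:poor}, it arrives at a poor class with probability at most $(3k)^rL^{-3}$.

In every other phase, both rooms are large and all the intermediate measures have norm $O(1)$. Poor vertices have density at most $L^{-3}$ there, so the phase arrives at one with probability $O(L^{-3/2})$.

The total probability is $O(R^{-10}+\ell L^{-3/2})=o(1)$. This completes the proof of Theorem~\ref{thm:walk}. \qed

\section{Conclusion}

A table with worst-case queries can have both the optimal number of probes, to leading order, and the optimal update time, at every load factor. We have not determined the lower-order term in the number of probes. Can $\ln\epsilon^{-1}+O(1)$ probes, as in \cite{KM}, be combined with the update time obtained here? We also leave open whether these bounds are compatible with constant expected query time or with resizing, and whether they can be achieved with practical constants.

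\end{document}
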